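\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{problemalpha}{Problem}
\renewcommand{\theproblemalpha}{\Alph{problemalpha}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dep}{dp}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Jbar}{\overline{\mathcal J}_{d,g}}
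\newcommand{\Mg}{\overline M_g}
\newcommand{\step}[1]{\smallskip\noindent\underline{Step #1.}}

\begin{document}

\title{The Hassett--Keel program for the universal Jacobian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We carry out the Hassett--Keel program for Caporaso's compactified universal Jacobian for slopes greater than $9$, in genus at least five and in every characteristic. Let $\theta$ be the relative theta class. For $9<s<12$ and $\beta>0$, we prove that the section ring of $s\lambda-\delta+\beta\theta$ is finitely generated. Its Proj is a moduli space of rank one torsion-free sheaves on curves with double points, singled out by a Hilbert--Mumford condition. These models form a finite chamber decomposition. It contains the compactifications obtained by Bini, Felici, Melo and Viviani from polarized curves, and the models along $\beta=0$ fiber over the log canonical models of $\Mg$. We also compute the walls of Weierstrass tails: the wall at which an $A_{2m}$ singularity appears splits into $m+1$ walls, indexed by Brill--Noether strata.
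\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and previous related works}

The Hassett--Keel program seeks modular descriptions of the models of $\Mg$ defined by the divisors $K+\alpha\delta$, or equivalently by the divisors $s\lambda-\delta$ of slope $s=13/(2-\alpha)$. The steps at $s=11$ and $s=10$ are due to Hassett and Hyeon \cite{HH1,HH2}, and the step at $s=39/4$ to Alper, Fedorchuk, Smyth and van der Wyck \cite{AFSW}. Later steps were predicted in \cite{AFS}, and genus four was completed in \cite{ADLW}. Alper and Halpern-Leistner \cite{AHL} and Tasin and Viviani \cite{TV} have proposed to define the relevant stacks by the weights of isotrivial degenerations, and \cite{TV} determines which singularities this allows for $s\ge9$. Proper but non-projective moduli spaces of curves with double points were built by Gori, Modin and Pernice \cite{GMP2}.

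The universal Jacobian was compactified by Caporaso \cite{Cap}, as a GIT quotient of curves of large degree $d$ in $\mathbb P^{d-g}$. Pandharipande \cite{Pan} described her space in terms of sheaves on stable curves. Bini, Felici, Melo and Viviani \cite{BFMV} determined the quotient for all $d>2(2g-2)$ and found two further compactifications, in which cusps appear. In \cite[\S1.4]{BFMV} they raised the following question.

\smallskip
\noindent\textbf{Problem.} \emph{Extend these three compactifications to a Hassett--Keel program for Caporaso's stack $\Jbar$, and relate it to the program for $\Mg$.}
\smallskip

Lowering the degree does not by itself give such a program. For a given Jacobian it produces only a discrete set of polarizations, and none of them is pulled back from $\Mg$. We solve the problem for slopes greater than $9$, using a different GIT construction.

\subsection{Our results}

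Fix $g\ge5$ and $d>3g-3$, and put
\[
w=\frac{d+1-g}{2g-2}>1 .
\]
The bound on $d$ is a normalization, since $\Jbar$ depends only on $d$ modulo $2g-2$.

Let $\cU$ be the stack of curves $X$ of genus $g$ with at most double points and with $\omega_X$ ample. Let $\cJ$ be the stack of pairs $(X,I)$, where $X\in\cU$ and $I$ is a rank one torsion-free sheaf of degree $d$ which is \emph{slope semistable}, that is,
\[
\chi(I_Y)\ge w\deg_Y\omega_X\quad\text{for every subcurve }Y .
\]
The locus in $\cJ$ where $X$ is nodal is $\Jbar$ \cite[\S16.4]{BFMV}. With $\pi$ the universal curve, consider the classes
\begin{gather*}
\lambda=\det\pi_*\omega,\qquad \kappa=\langle\omega,\omega\rangle,\qquad \delta=12\lambda-\kappa,\\
\lambda_I=\det\pi_*I,\qquad \xi=\det\pi_*(I\otimes\omega)-\lambda_I,\qquad \theta=w\xi-\lambda_I .
\end{gather*}
Scalar automorphisms of $I$ act trivially on $\theta$, and on the Jacobian of a smooth curve $\theta$ is numerically the theta divisor. For rational $9<s<12$ and $\beta>0$, set
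\[
D=s\lambda-\delta+\beta\theta,\qquad J(s,\beta)=\Proj\bigoplus_{m}H^0(\Jbar,mD).
\]
In characteristic zero the canonical class of Caporaso's space is $14\lambda-2\delta$ \cite{BFV,CMKV}. Thus, for fixed $s$ and decreasing $\beta$, these are the models of the log minimal model program with scaling of $\theta$.

We call $X\in\cU$ \emph{mild} if each singular point is either of type $A_n$ with $n\le6$, or of type $A_7$ with a branch on a smooth rational component that contains no other singular point of $X$. A \emph{degeneration} of $(X,I)$ is a $\Gm$-equivariant family in $\cJ$ over $\mathbb A^1$ with fiber $(X,I)$ over $1$. The \emph{weight} of a line bundle along it is the order at $0$ of an invariant trivialization over $\Gm$. We say that $(X,I)$ is \emph{$(s,\beta)$-semistable} if $X$ is mild and $D$ has non-negative weight along every degeneration of $(X,I)$.

\begin{theoremalpha}\label{A}
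Let $g\ge5$, $9<s<12$ and $\beta>0$. The ground field may have any characteristic.
\begin{enumerate}[(i)]
\item The $(s,\beta)$-semistable pairs form an open substack $\cJ(s,\beta)\subset\cJ$. It is the complement of the stable base locus of $D$.
\item The section ring of $D$ is finitely generated, and $J(s,\beta)$ is an adequate moduli space for $\cJ(s,\beta)$ (a good moduli space in characteristic zero). It is a normal projective variety containing the universal Jacobian $J_{d,g}$ as a dense open subset.
\end{enumerate}
\end{theoremalpha}

If we delete the sheaf from the proof, we get the same statement for $\cU$ and $s\lambda-\delta$. We write $\cU(s)\to M(s)$ for the resulting stack and moduli space, so that $M(s)$ is the Hassett--Keel model of slope $s$. The next theorem describes how the models fit together.

\begin{theoremalpha}\label{B}
\leavevmode
\begin{enumerate}[(i)]
\item Finitely many rational lines cut the strip $9<s<12$, $\beta>0$ into cells on which $\cJ(s,\beta)$ is constant. If $(s_0,\beta_0)$ lies in the closure of the cell of $(s,\beta)$, then $\cJ(s,\beta)\subset\cJ(s_0,\beta_0)$, and this induces a birational morphism $J(s,\beta)\to J(s_0,\beta_0)$. For $s>11$ we have $\cJ(s,\beta)=\Jbar$.
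\item For fixed $s$ and small $\beta$, forgetting the sheaf gives a morphism $\cJ(s,\beta)\to\cU(s)$ and a surjection $J(s,\beta)\to M(s)$. Over a GIT-stable curve of $\cU(s)$, every slope semistable sheaf occurs.
\item Let $j\ge1$ and $c=j(2w+j+1)/2$, and suppose that $d'=d+j(2g-2)$ is neither $\frac72(2g-2)$ nor $4(2g-2)$. Then the quotient of the locus of connected Chow semistable curves of degree $d'$ is $J\big(12-2(w+j)/c,\ 1/c\big)$.
\end{enumerate}
\end{theoremalpha}

For $3g-3<d<4g-4$, the values $j=1,2,3$ give the three compactifications of \cite{BFMV}. Their two critical values come from special and non-special elliptic tails. This is the case $m=1$ of the following result.

\begin{theoremalpha}\label{C}
Let $m\in\{1,2,3\}$. Let $X$ be obtained by attaching a smooth non-hyperelliptic curve of genus $g-m\ge3$ to a smooth curve $H$ of genus $m$, at a point $p\in H$ with $h^0(2p)=2$. Let $I$ be a slope semistable line bundle on $X$. Let $i\in\{0,\dots,m\}$ be the least degree of an effective divisor $E$ such that $I|_H(-E)$ is a multiple of $p$. Put
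\[
q=2m-1,\qquad n=\lceil wq\rceil,\qquad \tau_m=w\tbinom{n+q}2-(w+1)\tbinom n2 .
\]
Then $(X,I)$ is $(s,\beta)$-semistable if and only if
\[
(12-s)\,m^2\le q^2+\beta\Big(\tau_m-\tbinom{m-i+1}{2}\Big).
\]
When equality holds, $(X,I)$ degenerates inside $\cJ(s,\beta)$ to a pair in which $H$ is replaced by a rational curve with an $A_{2m}$ singularity.
\end{theoremalpha}

So two, three and four walls emanate from the points $s=11$, $39/4$ and $83/9$ of the axis $\beta=0$ (the last for $g\ge6$). They remove the Brill--Noether strata of the Jacobian of $H$ one at a time.

Let us explain the strategy. For a smooth curve with a line bundle over a valued field, we minimize an energy over lattices of differentials and of sections. The energy resembles the Chow height of the canonical curve \cite{CH,Bost,Zha}, with one change: the line bundle generated by the differentials is enlarged by the dualizing sheaf of the stable model. We prove that every minimizer is a family in $\cJ$. This plays the role of Gieseker's potential stability theorem \cite{Gie}. The energy is nef but need not come from a linear system, so we approximate it by regular functions on a frame bundle. These functions define an affine variety whose GIT quotient is $J(s,\beta)$.

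Several ideas are borrowed. Choosing models by minimizing a height goes back to \cite{Kol,LX}. Clifford's theorem enters as in Xiao's slope inequality \cite{Xiao}. The functions on dual graphs are the weight functions of \cite{BN}, and the sheaf is treated as in \cite{Sim}.

\subsection{Open problems}

Our argument stops at $s=9$, where triple points are expected \cite{AFS}. Also, Theorem \ref{A} gives a criterion and not a list of forbidden configurations, and Theorem \ref{C} computes only some of the walls.

\begin{problemalpha}
Describe $J(s,\beta)$ for $s\le 9$.
\end{problemalpha}

\begin{problemalpha}
List all the walls in the strip. In characteristic zero, the degenerations of the underlying curves are classified in \cite{GMP1}.
\end{problemalpha}

\subsection{Outline}

Sections \ref{S:stacks} and \ref{S:heights} introduce the frame bundle and the energy. Section \ref{S:pot} proves the potential stability theorem. The quotient is constructed in Section \ref{S:quot}, and its points are identified in Section \ref{S:crit}; this proves Theorem \ref{A}. Theorems \ref{B} and \ref{C} are proved in Sections \ref{S:var} and \ref{S:tails}.

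\subsection*{Conventions}

The field $k$ is algebraically closed. Curves are reduced, connected and projective. We write $I_Y$ for $I|_Y$ modulo torsion. In any characteristic, $A_{2m}$ denotes a unibranch singularity with semigroup $\langle2,2m+1\rangle$, and $A_{2m-1}$ denotes two smooth branches with contact of order $m$.

The letter $K$ denotes a finite extension of $k((t))$, with valuation ring $R$ and $\ord t=1$. We enlarge $K$ without comment, and minima are taken over all finite extensions. We put $\rho=12-s$, so that $0<\rho<3$ and $D=\kappa-\rho\lambda+\beta\theta$.

\section{Sheaves on curves with double points}\label{S:stacks}

For a connected subcurve $Y$ of $X\in\cU$, adjunction and the ampleness of $\omega_X$ give
\begin{equation}\label{E:genus}
p_a(Y)\le\deg_Y\omega_X<w\deg_Y\omega_X .
\end{equation}

\begin{lemma}\label{L:stacks}
\leavevmode
\begin{enumerate}[(i)]
\item If $(X,I)\in\cJ$, then $H^1(I)=0$ and $I$ is globally generated.
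\item The stacks $\cU$ and $\cJ$ are smooth, irreducible and of finite type. In both, the locus of non-nodal curves has codimension at least two. So does the locus in $\cJ$ where $I$ is not invertible.
\end{enumerate}
\end{lemma}

\begin{proof}
If (i) fails, then some $I'\subset I$ of colength at most one has a non-zero map to $\omega_X$. Let $Y$ be a connected component of the support of the image. Then $I'_Y\subset\omega_Y$, so $\chi(I_Y)\le\chi(\omega_Y)+1=p_a(Y)$. This contradicts \eqref{E:genus}.

The stacks are of finite type by (i), since $\omega_X^3$ is very ample \cite[Thm.~B]{Cat}. Double points are planar. Locally $I$ is the cokernel of a square matrix of size at most two, whose determinant is an equation of $X$. Deforming the local pair amounts to deforming this matrix, and on a curve there are no local-to-global obstructions. Hence both stacks are smooth (compare \cite{FGS}). A general perturbation of the matrix has smooth determinant, so smooth curves are dense. Having a singular point with degenerate tangent cone imposes two conditions on the perturbations of a local equation. This gives the codimension in $\cU$.

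Finally, every $I$ is the direct image of a line bundle on one of the finitely many partial normalizations $X'$ of $X$ \cite[\S7]{Bass}. These sheaves form a stack of dimension $p_a(X')-1$, which equals $g-1$ for $X'=X$ and is smaller otherwise. The remaining claims follow.
\end{proof}

In particular, $mD$ has the same sections on $\cJ$ and on $\Jbar$. Moreover $H^0(\cJ,\cO)=k$, because $\Jbar$ has a projective moduli space. The Riemann--Roch isomorphisms
\begin{equation}\label{E:RR}
\det\pi_*\omega^n=\lambda+\tbinom n2\kappa,\qquad
\det\pi_*(I\otimes\omega^n)=\lambda_I+n\xi+\tbinom n2\kappa\qquad(n\ge1)
\end{equation}
hold where $I$ is invertible, hence on all of $\cJ$.

Let $P\to\cJ$ be the bundle of bases of $H^0(\omega)$, $H^0(\omega^3)$, $H^0(I)$ and $\xi$. It is a torsor under
\[
G=\GL_g\times\GL_{5g-5}\times\GL_{d+1-g}\times\Gm .
\]
It is affine over an open subset of a relative Quot scheme over the Hilbert scheme of tricanonical curves. So $P$ is a smooth variety, and a combination of the bundles \eqref{E:RR} is ample on it. These bundles are torsion on $P$, so \emph{$P$ is quasi-affine}. The class $D$ is a rational character of $G$, and the sections of $mD$ are the corresponding semi-invariant functions on $P$.

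Let $P^\circ\subset P$ be the locus of smooth curves. Fix a normal projective compactification $\bar P$ of $P$, smooth if $\operatorname{char}k=0$, such that $\bar P\setminus P$ is the support of an effective Cartier divisor $B$.

\section{Preliminaries on GIT and heights}\label{S:heights}

\subsection{GIT over a valued field}

The order of a vector is the least order of its coordinates. Let $V_1,\dots,V_l$ be representations of a reductive group $G$ over $k$, and let $v_i\in V_i(K)$ be non-zero. Given rational numbers $c_i\ge0$ and a rational character $\chi$, put
\[
\phi(\sigma)=-\sum c_i\ord(\sigma v_i)-\ord\chi(\sigma),\qquad \sigma\in G(\bar K).
\]
Taking tensor products, we can write $m\phi(\sigma)=-\ord(\sigma v)$ for a single vector $v$ and some $m>0$.

\begin{fact}\label{F:GIT}
\leavevmode
\begin{enumerate}[(i)]
\item For a cocharacter $\nu$ defined over $k$, the function $\epsilon\mapsto\phi(\nu(t^\epsilon))$ is convex and piecewise linear, and its right slope at $0$ is a linear form in $(c_i,\chi)$. The function $\phi$ is minimal at the identity if and only if all these slopes are non-negative. Finitely many $\nu$ suffice for all $(c_i,\chi)$, and the resulting forms belong to a finite list depending only on the $V_i$.
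\item If $\phi$ is bounded below, it attains its minimum. If $f_j$ are homogeneous generators of the invariants, then $-m\min\phi=\min_j\ord f_j(v)/\deg f_j$.
\end{enumerate}
\end{fact}

This is the Hilbert--Mumford criterion combined with semistable reduction \cite[Lemma~5.3]{Mum}; see also \cite{Zha}. Indeed, $\phi$ is minimal at $\sigma$ exactly when $[\sigma v]$ has semistable reduction, and only finitely many weight polytopes occur.

\subsection{The energy}

An \emph{arc} is a point $\gamma\in P^\circ(K)$. It is \emph{integral} if it extends to $P(R)$. Two arcs are \emph{equivalent} if they differ by an element of $G(K)$. An arc gives a smooth pair $(C,\cL)$ over $K$ and lattices
\[
\Lambda\subset H^0(\omega_C),\qquad\Lambda_3\subset H^0(\omega_C^3),\qquad\Gamma\subset H^0(\cL),\qquad\Xi\subset\xi .
\]
Fix bases of the lines $\lambda,\kappa,\lambda_I,\xi$ of $(C,\cL)$. If $e$ is such a basis, the lattice $t^{-n}Re$ has \emph{degree} $n$. The degree of a lattice of higher rank is that of its determinant.

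Let $A$ and $A'$ be $\Q$-line bundles on a projective model of $C$, each extending $\omega_C$. Let $M$ be one extending $\cL$. We write $A\cdot A'$ and $A\cdot M$ for the degrees of the Deligne pairings; they are unchanged by pulling back to a higher model. We write $A'\le A$ if $A-A'$ is an effective vertical divisor. Suppose that $A'\le A$, and that $A$ and $M$ are nef on the special fiber. Then
\begin{equation}\label{E:mono}
A'\cdot M\le A\cdot M\qquad\text{and}\qquad A'^2\le A^2 .
\end{equation}
By Zariski's lemma, the second inequality is strict if $A'$ is nef and $A'\neq A$.

Let $\cS$ be the stable model of $C$. On a sufficiently high model, let $L=L_\gamma$ be the $\Q$-line bundle such that $L^3$ is generated by $\omega_\cS^3$, the cubic monomials in $\Lambda$, and $\Lambda_3$. Let $M=M_\Gamma$ be the line bundle generated by $\Gamma$. We also write $L_\Lambda$ for the line bundle generated by $\omega_\cS$ and $\Lambda$ alone. All three are semiample. Define the \emph{energy}
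\[
F(\gamma)=L^2-\rho\deg\Lambda+\beta\,(wL\cdot M-\deg\Gamma).
\]
Put
\[
N_1=L^2-\tfrac13(\deg\Lambda_3-\deg\Lambda),\qquad N_2=L\cdot M-\deg\Xi,\qquad h=F-N_1-\beta wN_2 .
\]
Then $h(\gamma)$ is the degree of the lattice that $\gamma$ defines in $D$. Hence, for a section $\varphi$ of $mD$,
\begin{equation}\label{E:height}
\ord\varphi(\gamma)-m\,h(\gamma)\ \text{ is the same for all equivalent arcs.}
\end{equation}

\begin{lemma}\label{L:integral}
If $\gamma$ is integral, with family $(\cX,\cI)$, then $L=\omega_\cX$ and $N_1=N_2=0$. In particular $F(\gamma)=h(\gamma)$.
\end{lemma}

\begin{proof}
The sections of $\omega_\cS^3$ are regular on every normal model, because $\cS$ has canonical singularities. The lattice $\Lambda_3$ generates $\omega_\cX^3$. So $L=\omega_\cX$, and $N_1=0$ by \eqref{E:RR}. The derived direct image of $M$ on $\cX$ differs from $\cI$ by sheaves of finite length, whose Euler characteristics do not change on twisting by $\omega_\cX$. Therefore $\omega_\cX\cdot M=\deg\Xi$.
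\end{proof}

Choose a normal projective variety $W$ with a generically finite surjection to $\bar P$, such that the family over the preimage $W^\circ$ of $P^\circ$ extends to a stable family $\cS\to W$. Cover $W$ by finitely many affine opens $W_\alpha$. Every arc $\gamma$ has a lift $\tilde\gamma\colon\Spec R\to W_\alpha$ for some $\alpha$.

\begin{lemma}\label{L:res}
For each $\alpha$ there are representations $V_1,V_2$ of $G$ and morphisms $v_i\colon W_\alpha\cap W^\circ\to V_i$ such that, for all such $\gamma$ and all $\sigma\in G(K)$,
\[
9L_{\sigma\gamma}^2=3(\deg\Lambda_3-\deg\Lambda)-\ord(\sigma v_1(\tilde\gamma)),\qquad
3L_{\sigma\gamma}\cdot M_{\sigma\gamma}=3\deg\Xi-\ord(\sigma v_2(\tilde\gamma)).
\]
The lattices on the right are those of $\gamma$.
\end{lemma}

\begin{proof}
Choose a finite-dimensional $k$-space $V_0$ of sections generating $\omega_\cS^3$ over $W_\alpha$. The frames map $V=V_0\oplus\operatorname{Sym}^3k^g\oplus k^{5g-5}$ to sections of $\omega^3$, and $V'=k^{d+1-g}$ to sections of $\cL$. The resultant of two sections is a section of the Deligne pairing, which the frames trivialize. So resultants define polynomials $v_1$ on $V\times V$ and $v_2$ on $V\times V'$, with coefficients regular on $W_\alpha\cap W^\circ$. Changing the frames transforms them by the natural action of $G$.

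Along an arc, two general elements of $V$ have no common zero as sections of $L^3$. Hence the coefficients of $v_1$ generate the lattice $\langle L^3,L^3\rangle$. The same holds for $v_2$ and $\langle L^3,M\rangle$.
\end{proof}

Thus Fact \ref{F:GIT} applies to $F$ on each equivalence class of arcs. By the same argument, it applies to intersection numbers of line bundles generated by some of the lattices together with fixed sections.

\begin{lemma}\label{L:min}
The energy attains its minimum on each equivalence class.
\end{lemma}

\begin{proof}
We bound it below. The canonical image of $C$ is linearly semistable by Clifford's theorem, hence Chow semistable \cite[Thm.~4.12]{Mum}. So the line bundle generated by $\Lambda$ has self-intersection at least $(4-4/g)\deg\Lambda-c$, with $c$ independent of $\Lambda$. By \eqref{E:mono}, the same bound holds for $L^2$, and also $L^2\ge\omega_\cS^2$. Since $0<\rho<4-4/g$, the function $L^2-\rho\deg\Lambda$ is bounded below.

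The other term is at least $\beta(w\,\omega_\cS\cdot M-\deg\Gamma)$, which is invariant under scaling $\Gamma$. Extend $\cL$ to a line bundle $\bar\cL$ on a regular semistable model. Scale $\Gamma$ so that it lies in $H^0(\bar\cL)$ and contains a section that is non-zero on some component. Then $\deg\Gamma$ is bounded above. The order of this section, as a function on the dual graph, has slopes bounded by $\sum_Z|\deg_Z\bar\cL|$. So its order along every component is bounded, and $\omega_\cS\cdot M$ is bounded below.
\end{proof}

\begin{lemma}\label{L:sheaf}
Let $\cX\to\Spec R$ be a family in $\cU$.
\begin{enumerate}[(i)]
\item Two slope semistable extensions to $\cX$ of the same sheaf give lattices of the same degree in $\theta$.
\item Suppose that the generic fiber is $C$. The function $w\,\omega_\cX\cdot M_\Gamma-\deg\Gamma$ attains its minimum. The minimizers are the lattices $H^0(\cI)$, where $\cI$ is a slope semistable extension of $\cL$.
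\end{enumerate}
\end{lemma}

\begin{proof}
(i) Scale the extensions so that $\cI'\subset\cI$, and let $Q=\cI/\cI'$. Passing from $\cI$ to $\cI'$ changes the degree by a positive multiple of $\chi(Q)-w(\chi(Q\otimes\omega)-\chi(Q))$. This is non-negative, because $Q$ is filtered by quotients of the special fiber of $\cI$. Now exchange the two extensions.

(ii) The minimum exists by the proof of Lemma \ref{L:min}. Given a minimizer $\Gamma$, let $\cI$ be the reflexive hull of the sheaf it generates on the normal surface $\cX$. Its special fiber $I$ is torsion-free. The number $\omega_\cX\cdot M_\Gamma$ depends only on $\cI$, so $\Gamma=H^0(\cI)$. For a subcurve $Y$, comparing $\Gamma$ with the kernel of $\Gamma\to H^0(I_Y)$ gives
\[
w\deg_Y\omega_X\le h^0(I_Y).
\]
If $H^1(I)\ne0$, then $I_Y\subset\omega_Y$ for some connected $Y$, which contradicts \eqref{E:genus}. So $H^1(I_Y)=0$ for all $Y$, and $I$ is slope semistable. The converse follows from (i) and Lemma \ref{L:integral}.
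\end{proof}

\section{Potential stability theorem}\label{S:pot}

Call an arc $\gamma$ \emph{tight} if $F(\gamma')\ge F(\gamma)$ for every equivalent arc $\gamma'$ with $L_{\gamma'}\le L_\gamma$. Minimizers of $F$ are tight. The aim of this section is to prove the following.

\begin{thm}[Potential stability]\label{T:pot}
Let $\gamma$ be tight. There is an equivalent integral arc, with family $(\cX,\cI)$, that has the same $L$, $\Lambda$ and $\Gamma$, and the special fiber of $\cX$ is mild. Moreover:
\begin{enumerate}[(i)]
\item if $N_1(\gamma)=N_2(\gamma)=0$, then $\gamma$ itself is integral;
\item if $\rho<1$, or if $\cS$ is smooth over $R$, then $\cX=\cS$.
\end{enumerate}
\end{thm}

\subsection{Functions on the dual graph}\label{SS:graph}

Let $\cC$ be a regular semistable model dominating $\cS$. We freely blow up smooth points of its special fiber, and extend $K$ and resolve. Each edge of the dual graph has length equal to the order of a uniformizer, so these operations only add or subdivide edges. We identify a vertical $\Q$-divisor with a function on the graph that is affine on edges, so that the divisor of $t$ is the constant $1$. Its degree on a component is the sum of the outgoing slopes.

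The \emph{core} is the graph of the minimal regular model. The other components are \emph{outer}, and they form rational trees attached to the core. Let $\dep$ be the distance to the core, so that $\omega_\cC=\omega_\cS(\dep)$. If $Q$ is a connected subcurve of the core, the degree of $\omega_\cS(\phi)$ on $Q$ together with its attached trees is
\begin{equation}\label{E:flow}
2p_a(Q)-2+\sum(1+\text{slope of }\phi),
\end{equation}
where the sum is over the core edges leaving $Q$.

Let $L$ be a semiample line bundle of the form
\[
L=\omega_\cS(\psi)=\omega_\cC(f),\qquad\psi\ge0,\qquad f=\psi-\dep .
\]
It defines a contraction $\cC\to\cX$, where $\cX$ is normal with reduced special fiber $X$. On an outer edge, the slope of $\psi$ towards the core is the degree of $L$ on the subtree beyond that edge. So, going outwards, $\psi$ does not increase and $f$ strictly decreases.

For a given point $x\in X$, we may assume that its preimage $C_x$ is a curve. The branches $b$ of $X$ at $x$ are the edges leading from components $Z$ of $X$ into $C_x$. A branch is a \emph{core} branch if this edge lies in the core. Otherwise it is \emph{inward} or \emph{outward}, according to whether it points towards the core or away from it. Let $q_b$ be the slope of $\psi$ along $b$. An inward branch has $q_b\ge\deg_ZL\ge1$, with $q_b=\deg_ZL$ exactly when no component of $X$ lies beyond $Z$.

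Since $L$ has degree zero on $C_x$ and $\omega_\cS$ is nef, $\psi$ is superharmonic on $C_x$. There are therefore two cases.
\begin{itemize}
\item $\psi>0$ on $C_x$. These points form a closed set $\Sigma\subset X$, which contains every component with $\psi(Z)>0$.
\item $\psi$, all the $q_b$ and the degree of $\omega_\cS$ vanish on $C_x$. Then $C_x$ is a rational tree with one outward branch or two core branches, so $x$ is a smooth point or a node.
\end{itemize}
For a branch on $Z$ at a point of $\Sigma$, put $\hat q_b=q_b$ if $\psi(Z)=0$, and $\hat q_b=\infty$ otherwise. Then $\hat q_b\ge1$, and
\begin{equation}\label{E:deg}
\sum_{b\subset Z}\hat q_b\le\deg_ZL\qquad\text{if }\psi(Z)=0 .
\end{equation}

Suppose that a form $\eta$ generates $L$ along $C_x$. Then $t^{f(Z)}\eta$ restricts to a differential on $Z$. Its pole order along $b$ is $p_b=q_b+1$ for a core branch and $p_b=q_b+2$ for an inward branch. By adjunction on $C_x$,
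\begin{equation}\label{E:poles}
\sum_b(p_b-2)=2p_a(C_x)-2 .
\end{equation}

\subsection{The basic inequality}

Now let $\gamma$ be tight. Shrinking $\Lambda_3$ and using \eqref{E:mono} shows that $L=L_\Lambda$. Enlarging $\Lambda$ shows that $\Lambda=H^0(L)$. Again by \eqref{E:mono},
\begin{equation}\label{E:tight}
L^2-L_{\Lambda'}^2\le\rho\,(\deg\Lambda-\deg\Lambda')\qquad\text{for all }\Lambda'\subset\Lambda .
\end{equation}
Where $\psi>0$, the lattice $\Lambda$ generates $L$. So near $\Sigma$, the bundle $L$ descends to a line bundle on $\cX$ that is generated by $\Lambda$ and is ample on $\Sigma$.

\begin{lemma}\label{L:basic}
Let $T\subset\Sigma$ be closed, and let $Y$ be the union of the components of $X$ contained in $T$. For each branch $b$ at a point of $T$ that does not lie on $Y$, choose a rational number $a_b$. Assume that
\begin{equation}\label{E:hyp}
0<a_b\le\hat q_b,\qquad\sum_{b\subset Z}a_b\le\deg_ZL\quad\text{for each component }Z\not\subset Y .
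\end{equation}
Let $\eta_1,\dots,\eta_g$ be a basis of $\Lambda$ and let $r_i\in[0,1]$ be rational. Assume that every $\eta_i$ with $r_i<1$ vanishes on $T$, and vanishes to order at least $(1-r_i)a_b$ along each $b$. Then
\[
2\deg_YL+\sum a_b\le\rho\sum r_i .
\]
\end{lemma}

\begin{proof}
Fix a small rational $\epsilon>0$. Let $E$ be the function equal to $\epsilon$ on the components of $\cC$ mapping into $T$ and to $0$ on the other components. On the edge $b$, let it rise with slope $a_b$ until it reaches $\epsilon$. By \eqref{E:hyp}, $L(-E)$ is nef and $E\le\psi$. If $r_i<1$, the order of $\eta_i$ as a section of $L$ is positive over $T$ and is at least $(1-r_i)E$ along each $b$. So all the forms $t^{\epsilon r_i}\eta_i$ are sections of $L(-E)$.

The lattice $\Lambda'$ that they span therefore has $L_{\Lambda'}\le L(-E)$. Since
\[
L^2-L(-E)^2=\epsilon\Big(2\deg_YL+\sum a_b\Big),
\]
the lemma follows from \eqref{E:tight}.
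\end{proof}

\subsection{Proof of Theorem \ref{T:pot}}
\leavevmode

\step{1} \emph{A bound at each point.} Let $x\in\Sigma$, and let $\Lambda_x\subset\Lambda$ be the set of forms vanishing at $x$. Let $T$ be the set of their common zeros in $\Sigma$, which is finite. Take $a_b=\min(\hat q_b,\ord_b\Lambda_x)$ and $r=(1,0,\dots,0)$. The second condition in \eqref{E:hyp} follows from \eqref{E:deg} if $\psi(Z)=0$, and from counting zeros of a form in $\Lambda_x$ otherwise. Lemma \ref{L:basic} gives
\begin{equation}\label{E:point}
\sum_{b\text{ at }T}\min(\hat q_b,\ord_b\Lambda_x)\le\rho<3 .
\end{equation}
Each summand is a positive integer. So $X$ has at most two branches at $x$, and $\Sigma=\emptyset$ if $\rho<1$. A point with an outward branch has $C_x$ rational, so it is smooth or a node.

\step{2} \emph{Let $Y$ be a connected component of the union of the components of $X$ on which $f$ is maximal. Then $Y\not\subset\Sigma$.}

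Suppose that $Y\subset\Sigma$. Let $e=\deg_YL$, and let $V$ be the image of $\Lambda$ in $H^0(L|_Y)$. Multiplication by $t^{\max f}$ maps $L$ to $\omega_\cX$ and induces an injection $\iota\colon L|_Y\to\omega_Y$. Let $v_0\in V$ be general, with zero scheme $\Delta$. The pairing
\[
(v,v')\mapsto\sum_{y\in \Delta}\operatorname{Res}_y\big(\iota(v)v'/v_0\big)
\]
is non-degenerate on the $e$-dimensional space $H^0(L|_\Delta)$. By the residue theorem, $V/v_0$ is isotropic. This gives Clifford's bound $\dim V\le e/2+1$.

Apply Lemma \ref{L:basic} with $T=Y$ and $r_i\in\{0,1\}$. If $Y=X$, we get $4g-4<3g$, which is false. Otherwise choose the $a_b$ with sum $1$; we get $2e+1<3\dim V$. Since $\dim V\ge2$, this forces $e=\dim V=2$. Now take $x\in Y$ lying on another component of $X$. The branches on $Y$ contribute $2$ to \eqref{E:point}, and that component contributes at least $1$. This is a contradiction.

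It follows that $f\le0$ on the components of $X$. In particular, $\psi=f=0$ on its core components.

\step{3} \emph{If $x\in\Sigma$ has no outward branch, then $f$ takes the same value on the components through $x$.}

Here all $p_b\ge2$. Let $\eta\in\Lambda$ generate $L$ at $x$. Suppose that there are branches $b\subset Z$ and $b'\subset Z'$ with $f(Z)<f(Z')$. Then $b$ is inward. Near $x$, the form $t^{f(Z')}\eta$ is a section of $\omega_{Z'}$ with a pole, so $b'$ is singular. By \eqref{E:point}, $\hat q_{b'}=1$. Thus $\psi(Z')=0$ and $q_{b'}=1$.

\emph{Case 1: $b'$ is inward.} Then $C_x$ contains the core, and $L$ has total degree $1$ outside the subtree rooted at $Z$. Follow the paths from $Z$ and $Z'$ towards the core, and stop when they meet each other or reach the core. Call the endpoints $z$ and $z'$.

We claim that $\psi(z')\ge\psi(z)$. We may assume $z\ne z'$. Let $Q$ be a connected component of the locus in the core where $\psi$ is minimal. If $Q$ is the whole core, the claim is clear. Otherwise \eqref{E:flow} shows that $L$ has degree at least $2$ on $Q$ and its trees, so $z\in Q$. This proves the claim.

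Now $\psi(z')$ is the distance from $Z'$ to $z'$, and $\psi(z)$ is at least the distance from $Z$ to $z$. Hence $\dep Z'\ge\dep Z$, and $f(Z')=-\dep Z'\le f(Z)$. This is a contradiction.

\emph{Case 2: $b'$ is a core branch.} Put $g_x=p_a(C_x)$. By \eqref{E:poles}, $q_b=2g_x-2$, so $q_b\ge2$. By \eqref{E:point}, there is $\eta'\in\Lambda_x$ such that $u=\eta'/\eta$ has order one along $b$.

For $c\in\bar K$ of positive order, let $\psi_c\le\psi$ be the pole order of $\eta'-c\eta$ as a section of $\omega_\cS$. Then $\psi_c(Z)=\psi(Z)\ge0$ and $\psi_c(Z')\le0$. The slope of $\psi_c$ along $b$ is $q_b-1\ge1$. So $\eta'-c\eta$ has $q_b-1$ zeros in the subtree rooted at $Z$, and $\psi_c>0$ at the point $z$ where this tree meets the core.

Let $Q_c$ be the largest connected subcurve of the core containing $z$ on which $\psi_c>0$. It lies in $C_x$. By \eqref{E:flow}, the form $\eta'-c\eta$ has at most $2p_a(Q_c)-2$ zeros on $Q_c$ and its trees. Since $q_b-1=2g_x-3$, we get $p_a(Q_c)=g_x$. We also see that at most one of these zeros lies outside the tree of $Z$.

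In particular, every $Q_c$ contains the smallest connected subcurve $Q\subset C_x$ of genus $g_x$. In the minimal regular model, remove from $Q$ its points on other components and the point where the tree of $Z$ is attached. The points of $C$ specializing to the remaining open set form a connected affinoid whose reduction has genus $g_x>0$. On it $|u|<1$, and $u$ takes each value at most once, counted with multiplicity. So $u$ is injective and \'etale, and embeds the affinoid in a disc. This is impossible, since affinoid subdomains of a disc have genus zero.

\step{4} \emph{Every point $x$ as in Step 3 is a double point.}

By Step 3, $t^f\eta$ generates $\omega_\cX$ near $x$. So $X$ is Gorenstein at $x$, and the $p_b$ are the exponents of the conductor.

Suppose that $x$ is unibranch. By \eqref{E:point}, either its multiplicity is at most two, or $\hat q_b\le2$ and $p_b\le4$. A symmetric semigroup with conductor at most $4$ contains $2$, so we are done in both cases.

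Suppose that $x$ has two branches, meeting with length $\mu$. Then $p_b=2\delta_b+\mu$, where $\delta_b$ is the delta invariant of $b$. If $b$ is singular, then $\hat q_b=1$ and $p_b\le3$. So $b$ is an ordinary cusp and $\mu=1$. The dualizing module of $b$ is then isomorphic to its maximal ideal, which is absurd because a cusp is Gorenstein. Hence both branches are smooth, with contact $p_b=p_{b'}$.

\step{5} \emph{The function $f$ vanishes on all components of $X$, and $X$ is mild.}

We first make an observation. Let $x$ be as in Step 4, of type $A_n$ with $n\ge6$. Put $T=\{x\}$, and put $a_b=6$ if $x$ is unibranch and $a_b=3$ otherwise. The orders less than $a_b$ of functions at $x$ are $0$, $a_b/3$ and $2a_b/3$, and they agree on the two branches if there are two. So we can take $r=(1,\frac23,\frac13,0,\dots,0)$, and Lemma \ref{L:basic} would give $6\le2\rho$. Therefore
\begin{equation}\label{E:star}
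\text{these numbers }a_b\text{ cannot satisfy \eqref{E:hyp}.}
\end{equation}

Let $Z$ be an outer component of $X$ with no outer component of $X$ between it and the core. Let $b$ be its inward branch, at the point $x\in\Sigma$, and let $e=\deg_ZL$. The core components of $X$ have $\psi=0$, so $x$ has no outward branch.

If $x$ is unibranch, then $C_x$ contains the core, and $Z$ is the only component where $f$ is maximal. By Step 2, $\psi(Z)=0$. So $q_b=e=2g-2$ and $x$ has type $A_{2g}$, against \eqref{E:star}. Hence $x$ has a second branch $b'\subset Z'$. We claim that
\begin{equation}\label{E:tail}
\psi(Z')=0\ \text{ and }\ e<q_b\quad\Longrightarrow\quad q_{b'}\le e+1 .
\end{equation}
Indeed, under these assumptions some component of $X$ lies beyond $Z$, so $Z\subset\Sigma$. Apply Lemma \ref{L:basic} with $T=Z$, with $a_{b'}=q_{b'}$, and with $a=1$ on the branches beyond $Z$. Forms vanishing on $Z$ vanish along $b'$ to order at least $p_{b'}>q_{b'}$. They have codimension at most $e+1$, since $Z$ is rational. So $2e+1+q_{b'}<3(e+1)$, which proves \eqref{E:tail}.

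Suppose that $b'$ is inward. Then $q_b=q_{b'}=g-1$, and $f$ is maximal exactly on $Z\cup Z'$. By Step 2 and symmetry, we may assume that $\psi(Z')=0$. Then $\deg_{Z'}L=g-1$, and \eqref{E:tail} gives $e\ge g-2\ge3$. This contradicts \eqref{E:star}.

So $b'$ is a core branch. Then $f(Z)=f(Z')=0$ and $q_{b'}=q_b+1$. Now \eqref{E:tail} gives $e=q_b$, so no component lies beyond $Z$. This proves that $f=0$ on all components of $X$. Hence $L=\omega_\cX$ and $X\in\cU$.

Finally, a point of type $A_n$ with $n\ge8$, or of type $A_7$ with two core branches, would contradict \eqref{E:star}, by \eqref{E:deg} and the formulas for $p_b$. So $X$ is mild.

\step{6} \emph{Conclusion.} By tightness and Lemma \ref{L:sheaf}, $\Gamma=H^0(\cI)$ for a slope semistable extension $\cI$. Frames of $(\cX,\cI)$ give the required integral arc.

We have $\Lambda_3\subset H^0(\omega_\cX^3)$. If $N_1=0$, these two lattices have the same degree, so they are equal. If $N_2=0$, then $\Xi$ is the lattice of $(\cX,\cI)$. This proves (i).

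For (ii) we must show that $\psi=0$. If $\rho<1$, this follows from Step 1. If $\cS$ is smooth, the core is a single vertex. By Step 5 it is a component of $X$, so $\psi$ vanishes on it, and hence everywhere. \qed

\section{Construction of the GIT quotient}\label{S:quot}

For an arc $\gamma$, let $B(\gamma)\ge0$ be its order of contact with $B$. It is zero exactly when $\gamma$ is integral. Put
\[
H(\gamma)=h(\gamma)-\min_\sigma F(\sigma\gamma).
\]
By Theorem \ref{T:pot} and Lemma \ref{L:integral}, this minimum is also the least value of $h$ on the integral arcs equivalent to $\gamma$.

\begin{prop}\label{P:coercive}
There is $\epsilon_0>0$ such that $\Phi:=\max(0,H,N_1,N_2)\ge\epsilon_0B$ on all arcs.
\end{prop}

\begin{proof}
If $\Phi(\gamma)=0$, then $F(\gamma)\le h(\gamma)\le\min F$. So $\gamma$ minimizes $F$ and $N_1=N_2=0$. By Theorem \ref{T:pot}(i), $B(\gamma)=0$.

Consider the arcs that lift to $W_\alpha$. By Lemma \ref{L:res} and Fact \ref{F:GIT}(ii), each of $H$, $N_1$, $N_2$ is a rational multiple of the order of a fractional ideal on $W_\alpha$. So on a suitable normalized blow-up of $W_\alpha$, the function $\Phi$ is the order of contact with an effective $\Q$-Cartier divisor. By the first paragraph, the support of this divisor contains every component of the pull-back of $B$. Comparing coefficients gives a constant for each of the finitely many $\alpha$.
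\end{proof}

\begin{prop}\label{P:approx}
Let $N$ be $N_1$ or $N_2$. There is a constant $c$ with the following property. For every sufficiently divisible $m$, there are finitely many $u_j\in\cO(P)$ such that
\[
\max_j\big(-\ord u_j(\gamma)\big)\ge mN(\gamma)-cB(\gamma)\qquad\text{for all arcs }\gamma .
\]
\end{prop}

\begin{proof}
We use Keel's theorem \cite[Thm.~0.4]{Keel}: the relative dualizing sheaf of the universal stable curve is nef, and it is semiample in positive characteristic.

The frames define a map from the smooth family over $W^\circ$ to $\mathbb P(\omega_\cS^3\oplus\cO^{\,l})\times\mathbb P^{d-g}$. Here the trivial summands correspond to the cubic monomials in $\Lambda$ and to $\Lambda_3$. After blowing up $W$, the closure of the image is flat over $W$. The two tautological bundles restrict to $L^3$ and $M$ along every arc. By Keel's theorem they are nef, and semiample in positive characteristic. Their Deligne pairings have the same properties, and the frames trivialize these pairings over $W^\circ$. Thus $N$ is the order of contact with a nef $\Q$-Cartier divisor on $W$, which is semiample in positive characteristic.

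Flatten $W\to\bar P$, take the norm of this divisor and divide by the degree. We obtain a divisor $\mathsf N$ with the same properties on a normal birational model $\mu\colon W'\to\bar P$. By Lemma \ref{L:integral}, $\mathsf N$ is supported over $B$. In positive characteristic, we let the $u_j$ be generating sections of $m\mathsf N$, and we are done.

Suppose that $\operatorname{char}k=0$. Let $A$ be very ample on $\bar P$ and let $n=\dim P$. Write $\bar{\mathsf N}=\mu_*\mathsf N$ and $\mu^*\bar{\mathsf N}=\mathsf N+E$. Then $E\ge0$ by the negativity lemma. Let $\mathfrak J$ be the asymptotic multiplier ideal of $m\bar{\mathsf N}+A$. We use two standard properties \cite[11.1.8, 11.2.4, 11.2.13]{Laz}.
\begin{itemize}
\item The sheaf $\cO(m\bar{\mathsf N}+A')\otimes\mathfrak J$ is globally generated, where $A'=K_{\bar P}+(n+2)A$.
\item The ideal $\mathfrak J^r$ contains the base ideal of $|r(m\bar{\mathsf N}+A)|$ for every $r$.
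\end{itemize}
Since $m\mathsf N+\mu^*A$ is nef and big, the base loci of its multiples are bounded by a fixed divisor \cite[2.3.9]{Laz}. Letting $r\to\infty$, we get $\ord\mathfrak J\le m\ord E$ for all divisorial valuations, and hence along all arcs.

Since $P$ is quasi-affine, finitely many sections generate $-A'$ on $P$. Along any arc, one of them vanishes to order at most $cB(\gamma)$, with $c$ independent of $m$. Multiplying them by generating sections of $\cO(m\bar{\mathsf N}+A')\otimes\mathfrak J$ gives the required functions.
\end{proof}

Choose $m$ with $c/m<\epsilon_0$, for both $N_1$ and $N_2$. Choose a finitely generated $G$-stable subalgebra of $\cO(P)$ that contains all the $u_j$ and whose spectrum $\hat P$ contains $P$ as an open subset. Let $\hat P^{ss}$ be the semistable locus for the character $D$. If an arc extends to $\hat P(R)$, then $N_i\le(c/m)B$ along it. Proposition \ref{P:coercive} now gives:
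\begin{equation}\label{E:key}
\text{an arc that extends to }\hat P(R)\text{ and has }H\le0\text{ is integral, and has }H=0 .
\end{equation}

\begin{thm}\label{T:quot}
We have $\hat P^{ss}\subset P$. For an integral arc $\gamma$ with special point $x$, the following are equivalent:
\begin{enumerate}[(a)]
\item $x\in\hat P^{ss}$;
\item some section of a positive multiple of $D$ on $\cJ$ is non-zero at $x$;
\item $\gamma$ minimizes $F$.
\end{enumerate}
The section ring of $D$ is finitely generated, and $\hat P^{ss}/\!\!/G=J(s,\beta)$. This is a normal projective variety containing $J_{d,g}$ as a dense open subset.
\end{thm}

\begin{proof}
Let $z\in\hat P^{ss}$, and let $\varphi$ be a semi-invariant with $\varphi(z)\ne0$. Choose an arc with limit $z$. The function $\varphi$ has order zero along it, and non-negative order along every integral arc. So $H\le0$ by \eqref{E:height}, and $z\in P$ by \eqref{E:key}. The same argument proves that (b) implies (c). Clearly (a) implies (b).

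Suppose that (a) fails. By the Hilbert--Mumford criterion \cite[Prop.~2.5]{King}, there is a cocharacter $\nu$ such that $\lim_{t\to0}\nu(t)x$ exists in $\hat P$ and $h(\nu(t^\epsilon)\gamma)<h(\gamma)$ for $\epsilon>0$. The coordinates of negative weight vanish at $x$. So for small $\epsilon$, the arc $\nu(t^\epsilon)\gamma$ extends to $\hat P(R)$. If (c) held, this arc would have $H<0$, against \eqref{E:key}.

In particular $\hat P^{ss}$ is non-empty. It is smooth and $H^0(\cJ,\cO)=k$, so the quotient is normal and projective. It is an adequate moduli space for $[\hat P^{ss}/G]$ \cite{Alp}. For large divisible $m$, every section of $mD$ on $\hat P^{ss}$ comes from a semi-invariant on $\hat P$, and so extends to $\cJ$. This identifies the quotient with $J(s,\beta)$ and proves finite generation.

By Theorem \ref{T:pot}(ii), the only minimizing family for a constant smooth pair is the constant one. So $P^\circ\subset\hat P^{ss}$, and the orbits in $P^\circ$ are closed in $\hat P^{ss}$. Thus $P^\circ$ is saturated, and its quotient $J_{d,g}$ is open in $J(s,\beta)$.
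\end{proof}

\section{A criterion of stability}\label{S:crit}

It remains to identify $[\hat P^{ss}/G]$ with $\cJ(s,\beta)$. We begin with a converse to the basic inequality.

\begin{lemma}\label{L:mild}
Let $\cX$ be a model of $C$ in $\cU$ with mild special fiber $X$, and let $\Lambda_0=H^0(\omega_\cX)$. Then $L_{\Lambda_0}=\omega_\cX$, and
\[
\omega_\cX^2-L_\Lambda^2\le\tfrac{17}6(\deg\Lambda_0-\deg\Lambda)\qquad\text{for all }\Lambda\subset\Lambda_0 .
\]
\end{lemma}

\begin{proof}
Use \S\ref{SS:graph} with $L=\omega_\cX$, so that $f=0$ on the components of $X$. Since $f$ decreases outwards, an outer component of $X$ has a single branch at a single singular point. That point also has a core branch, since otherwise its type would be $A_{2g}$ or $A_{2g+1}$. So the connected components of $\{\psi>0\}$ correspond to the non-nodal singular points $x$. Each contains $C_x$ and at most one outer component of $X$.

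Choose a basis $\eta_i$ of $\Lambda_0$ and $r_i\ge0$ such that the $t^{r_i}\eta_i$ span $\Lambda$. Let $\Lambda_\epsilon$ be spanned by the $t^{\epsilon r_i}\eta_i$. The function $L_{\Lambda_\epsilon}^2$ is convex in $\epsilon$, so it suffices to prove the inequality for $\Lambda_\epsilon$ with $\epsilon\ge0$ small. The case $\epsilon=0$ gives $L_{\Lambda_0}=\omega_\cX$.

Let $x$ have type $A_{2m}$ or $A_{2m+1}$. Let $V_x$ be the quotient of $\omega_{X,x}$ by the forms with at most simple poles. It has a basis with vanishing orders $o_j=2j$, respectively $o_j=j$, for $0\le j<m$. A core branch at $x$ has $q_b=2m-1$, respectively $q_b=m$.

The map $H^0(\omega_X)\to\bigoplus V_x$ is onto, since the seminormalization of $X$ is connected. The weights $r_i$ induce a quotient filtration on each $V_x$. Choose a basis of $V_x$ compatible with this filtration and with the vanishing orders. Let $r_{x,j}$ be its weights and $|r_x|$ their sum; this is the least total weight of a basis of $V_x$. Some of the $\eta_i$ form a basis of $\bigoplus V_x$, and by Laplace expansion they can be partitioned into bases of the $V_x$. Hence
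\[
\sum_x|r_x|\le\sum_i r_i .
\]

Lift the chosen bases to forms $\eta_{x,j}\in\Lambda_0$ with $t^{\epsilon r_{x,j}}\eta_{x,j}\in\Lambda_\epsilon$. Then $L_{\Lambda_\epsilon}\ge\omega_\cX(-E)$, where $E$ is zero on $\{\psi=0\}$, and on the region of $x$
\[
E=\min\big(\psi,\ \min_j(\epsilon r_{x,j}+\ord\eta_{x,j})\big).
\]
By \eqref{E:mono}, it is enough to bound
\[
\omega_\cX^2-\omega_\cX(-E)^2=2\sum_ZE(Z)\deg_Z\omega_X+\int(E')^2 .
\]
For small $\epsilon$, the function $E$ is non-constant only on edges adjacent to components of $X$.

A core branch $b$ at $x$ contributes $2\epsilon$ times the area under the Newton polygon of the points $(o_j,r_{x,j})$ and $(q_b,0)$. This polygon is a non-negative combination of the functions $o\mapsto(a-o)_+$, with $a$ equal to $q_b$ or to some $o_j$. So the contribution is at most
\[
\epsilon|r_x|\max_a\frac{a^2}{\sum_j(a-o_j)_+} .
\]
The maximum is at most $25/9$ for $A_2,A_4,A_6$. It is at most $4/3$ for $A_3,A_5$, and it is $3/2$ for $A_7$.

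An outer component $Z$ is embedded by $V_x=H^0(\omega_X|_Z)$ as a line or a conic. Together with its edges, it contributes $\epsilon$ times the Chow weight of this curve for the weights $r_{x,j}$. Lines and conics are Chow semistable, so this is at most $\frac43\epsilon|r_x|$.

The total for $x$ is thus at most $\epsilon|r_x|\max(\frac{25}9,\frac83,\frac32+\frac43)=\frac{17}6\epsilon|r_x|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Theorem \ref{T:quot}, it is enough to show that a point $x=(X,I)$ lies in $\hat P^{ss}$ exactly when it is $(s,\beta)$-semistable. If $x\in\hat P^{ss}$, then $X$ is mild by Theorem \ref{T:pot}. A section that is non-zero at $x$ forces all weights to be non-negative.

Conversely, let $X$ be mild and $x\notin\hat P^{ss}$. We construct a degeneration of negative weight. Choose an integral arc $\gamma$ through $x$, with family $(\cX,\cI)$, and put $\Lambda_0=H^0(\omega_\cX)$. For an equivalent arc $\gamma'$, let $\Pi(\gamma')$ be the self-intersection of the $\Q$-line bundle generated by $L_{\gamma'}$ and $\omega_\cX$. Let $F^*$ be the energy with $\rho=35/12$ and $\beta=1/(12wd)$.

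\smallskip
\noindent\underline{Claim:} $\gamma$ minimizes $F^*+3g\,\Pi$.

Let $\gamma'$ have data $L',M',\Lambda',\Gamma'$. Put $\ell=\deg\Lambda_0-\deg(\Lambda'\cap\Lambda_0)$. Let $a\ge0$ be the least number such that $L'\le\omega_\cX(a)$ at the generic points of $X$. Then $\Pi(\gamma')\ge\Pi(\gamma)+a$ and $\Lambda'\subset t^{-a}\Lambda_0$, so
\[
\deg\Lambda'\le\deg\Lambda_0-\ell+ga .
\]
Lemma \ref{L:mild} gives $L'^2\ge\omega_\cX^2-\frac{17}6\ell$ and $L'\ge\omega_\cX(-\ell)$. By Lemma \ref{L:sheaf}, $wL'\cdot M'-\deg\Gamma'$ is at least its value at $\gamma$ minus $wd\ell$. Adding these inequalities proves the Claim, since $\frac{35}{12}=\frac{17}6+\frac1{12}$ and $\frac{35}{12}<3$.

\smallskip
Now put $F_\tau=(1-\tau)(F^*+3g\,\Pi)+\tau F$ for $0\le\tau\le1$. This is an energy with parameters in our range, plus a non-decreasing function of $L$. So its minimizers are tight for those parameters. The arc $\gamma$ minimizes $F_0$ but not $F_1$. By Fact \ref{F:GIT}(i), there is a largest $\tau$ such that $\gamma$ minimizes $F_\tau$, and it is rational. The same Fact gives a cocharacter along which $F_\tau$ is initially constant and $F$ decreases. Hence $F_\tau$ has a minimizer $\gamma'$ with $F(\gamma')<F(\gamma)$. By Theorem \ref{T:pot}, we may take $\gamma'$ integral.

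By the Cartan decomposition, after changing both frames by $G(R)$, we have $\gamma'=\nu(t^{e})\gamma$ for a cocharacter $\nu$ and some $e>0$. Put $\gamma_\epsilon=\nu(t^\epsilon)\gamma$ for $0\le\epsilon\le e$. The functions $L^2$, $L\cdot M$ and $\Pi$ are convex in $\epsilon$, and $F_\tau$ is minimal at both ends. So $F_\tau$ is constant, and $L^2$ and $L\cdot M$ are affine. Then $N_1$ and $N_2$ are affine and vanish at both ends, so they vanish identically. By Theorem \ref{T:pot}(i), every $\gamma_\epsilon$ is integral.

For small $\epsilon$, the special point of $\gamma_\epsilon$ is $\lim_{t\to0}\nu(t)x$, as one sees in homogeneous coordinates on $\hat P$. So this limit exists in $P$. It gives a degeneration of $(X,I)$ of weight $(h(\gamma')-h(\gamma))/e<0$.
\end{proof}

If we omit $I$, $\Gamma$, $\Xi$, $M$ and $N_2$ and put $\beta=0$, Sections \ref{S:stacks}--\ref{S:crit} apply word for word to $\cU$. This gives the moduli space $\cU(s)\to M(s)$ of the introduction.

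\section{Variation of the quotient}\label{S:var}

\begin{proof}[Proof of Theorem \ref{B}]
(i) Fix an integral arc through each point of $\cJ$. By Theorem \ref{T:quot}, Lemma \ref{L:res} and Fact \ref{F:GIT}(i), the point is semistable exactly when $(s,\beta)$ satisfies certain non-strict linear inequalities. These belong to a finite list that does not depend on the point. This gives the cells and the inclusions. The induced morphisms are the identity on $J_{d,g}$. The statement for $s>11$ follows from Theorem \ref{T:pot}(ii) and Lemma \ref{L:sheaf}.

(ii) By (i), $\cJ(s,\beta)$ is constant for small $\beta$. An integral arc through one of its points minimizes $F$ for all small $\beta$. Letting $\beta\to0$, we see that it minimizes $L^2-\rho\deg\Lambda$. So its curve lies in $\cU(s)$. The induced morphism of projective varieties is dominant, hence surjective.

Now let $X\in\cU(s)$ be GIT-stable, and let $(\cX,\cI)$ be a smoothing of a pair $(X,I)\in\cJ$. Its generic fiber has a model $(\cX',\cI')$ in $\cJ(s,\beta)$. Both $\cX$ and $\cX'$ lie in $\cU(s)$, and $X$ is GIT-stable, so $\cX'=\cX$. By Lemma \ref{L:sheaf}(i), the two models have the same value of $h$. Hence $(X,I)\in\cJ(s,\beta)$.

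(iii) Put $I'=I\otimes\omega^j$ and $w'=w+j$. By \cite[\S\S1.2, 1.3, 16.4]{BFMV}, the connected Chow semistable curves of degree $d'$ are reduced and form an open substack $\mathcal V\subset\cJ$. It has a projective moduli space, on which the Chow invariants define a finite map.

On the locus where $I$ is invertible, these invariants are regular sections of multiples of
\[
\langle I',I'\rangle-\frac{2d'}{d'+1-g}\,\lambda_{I'} .
\]
We have $\langle I',I'\rangle=2\lambda_{I'}+\langle\omega,I'\rangle-2\lambda$ and $2d'/(d'+1-g)=2+1/w'$. By \eqref{E:RR}, $w'$ times the class above is $c\kappa-2w'\lambda+\theta$. This is $cD$ for the stated $(s,\beta)$.

By Lemma \ref{L:stacks}(ii), the invariants extend to $\cJ$. Every section of a multiple of $D$ on $\mathcal V$ is integral over them, so it extends as well. Hence the section rings of $D$ on $\mathcal V$ and on $\cJ$ agree.
\end{proof}

\section{Stability of Weierstrass tails}\label{S:tails}

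\begin{proof}[Proof of Theorem \ref{C}]
Write $X=Y\cup_pH$. By Theorem \ref{A}, we must find the degenerations of $(X,I)$ and compute their weights.

\step{1} \emph{The degenerations of $X$.} The total space of a degeneration in $\cU$ is locally a hypersurface in a smooth threefold. It is therefore the union of normal degenerations of $(Y,p)$ and $(H,p)$, with reduced special fibers meeting in a node.

Let $C$ be $Y$ or $H$. Its degeneration is dominated by an equivariant blow-up of $C\times\mathbb A^1$. If $C\times\{0\}$ is not contracted, any other components form rational trees. This is excluded by the ampleness of $\omega(p)$, so the degeneration is trivial.

Suppose that $C\times\{0\}$ is contracted. Its image is a double point, whose one or two branches correspond to points $y$, $y'$ of $C$. Near it, the ring of the special fiber is the associated graded, by weighted pole order, of the ring of functions with poles only at these points. A homogeneous element of total order two gives a function with polar divisor $2y$ or $y+y'$. So $C=H$, because $Y$ is not hyperelliptic.

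Since $p$ specializes to a smooth point, we may take $y=p$. A second branch is impossible: for $m\ge2$ because $p$ is a Weierstrass point, and for $m=1$ by ampleness. Ampleness also excludes further components.

So, up to base change, $X$ has exactly one non-trivial degeneration. It is obtained by blowing up $(p,0)$ in $H\times\mathbb A^1$ and contracting $H\times\{0\}$. It replaces $H$ by a rational curve with an $A_{2m}$ singularity.

\step{2} \emph{The weights.} Let $A$ be a non-special line bundle on $H$ with $\chi(A)=n'$. Define $i$ and $E$ for $A$ as in the statement, and put $a=m-i$. Extend $A$ reflexively over the degeneration, trivially along the section $p$. A section vanishing to order $j$ at $p$ then extends after division by $t^j$. So the weight of the determinant of cohomology is the sum of the vanishing orders at $p$.

Consider the integers $j$ at which $h^0(E+jp)$ jumps. They start at $0$, are stable under adding $2$, and miss exactly $a$ positive integers by Riemann--Roch. The missing ones are therefore $1,3,\dots,2a-1$. Hence the vanishing orders of $A$ are $0,\dots,n'+a-1$, with $n'-a,\,n'-a+2,\dots,n'+a-2$ removed. Their sum is
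\[
\tbinom{n'}2+\tbinom{a+1}2 .
\]

We have $\omega_X|_H=\cO(qp)$. Applying the formula to $\omega_X$ and $\omega_X^2$ gives $\wt\lambda=m^2$ and $\wt\kappa=q^2$. Applying it to $I$ and $I\otimes\omega_X$, with $n'=\chi(I|_H)$, gives
\[
\wt\theta=w\tbinom{n'+q}2-(w+1)\tbinom{n'}2-\tbinom{m-i+1}2 .
\]
Slope semistability means that $wq\le n'\le wq+1$. When two values of $n'$ are possible, they give the same result. So $\wt\theta=\tau_m-\binom{m-i+1}2$.

The limit sheaf is invertible at the node and has the same Euler characteristics on the two components, so it is slope semistable. By Lemma \ref{L:sheaf}(i), every other degeneration over the same family of curves has the same weight. Likewise, every degeneration that is trivial on the curve has weight zero. This proves the criterion.

If the weight is zero, a section of $mD$ that is non-zero at $(X,I)$ is also non-zero at the limit. So the limit lies in $\cJ(s,\beta)$.
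\end{proof}

\end{document}
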